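\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Oh}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathfrak M}
\newcommand{\N}{\mathfrak N}
\newcommand{\J}{\mathfrak J}
\newcommand{\Hi}{\mathfrak H}
\newcommand{\T}{\mathfrak T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pe}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\HH}{\mathbf H}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\df}{def}

\theoremstyle{plain}
\newtheorem{Thm}{\sc Theorem}[subsection]
\newtheorem{Prop}[Thm]{\sc Proposition}
\newtheorem{Lem}[Thm]{\sc Lemma}
\newtheorem{Cor}[Thm]{\sc Corollary}
\newtheorem{Facts}[Thm]{\sc Facts}
\newtheorem*{MThm}{\sc Main Theorem}
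\newtheorem*{CorA}{\sc Corollary A}
\newtheorem*{CorB}{\sc Corollary B}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}

\begin{document}

\title{Stable Cohomology of Moduli Spaces of Sheaves\\ on Surfaces in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, on every smooth projective surface in characteristic $p>0$, the \'etale cohomology of the moduli of slope stable sheaves of any rank stabilizes, as $c_2$ grows, to that of the moduli of sheaves of rank one. The coefficients may be any finite abelian group, including a $p$-group.
\end{abstract}

\tableofcontents

\section{Introduction}

In this article, we determine the \'etale cohomology in any fixed degree of the moduli spaces of slope stable sheaves with large second Chern class on a smooth projective surface of positive characteristic. No assumption is made on the surface, the polarization, the rank, or the characteristic. With $\ell$-adic coefficients, we obtain the stabilization of the Betti numbers conjectured by Coskun and Woolf. With $p$-adic coefficients, we obtain a statement which has no counterpart over the complex numbers.

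The problem comes from gauge theory. Atiyah and Jones \cite{AJ} predicted that the homology of the moduli space of instantons on $S^4$ becomes independent of the charge in a growing range of degrees. Taubes \cite{Ta} identified the limit for all four-manifolds. Stabilization itself was proved for $S^4$ by Boyer, Hurtubise, Mann, and Milgram \cite{BHMM}, for ruled surfaces by Hurtubise and Milgram \cite{HM}, and for rational surfaces by Gasparim \cite{Ga}.

On the algebraic side, Gieseker and Li \cite{GL} and O'Grady \cite{OG} showed that the moduli spaces of sheaves on a complex surface are irreducible for large $c_2$, and Li \cite{Li} computed their first two Betti numbers in rank two. In rank one, all Betti numbers are given by G\"ottsche's formula \cite{Go}. In higher rank, they have been computed for special surfaces, such as ruled, K3, and abelian surfaces (see \cite{Y1}, \cite{Y2}). Coskun and Woolf \cite{CW} conjectured that the Betti numbers always stabilize to those found in rank one, and proved this for smooth moduli spaces on rational surfaces with $K_X\cdot H<0$. Effective bounds for the plane are in \cite{Ma}, and the first two Betti numbers for bielliptic surfaces are studied in \cite{Pi}. We are not aware of a published result beyond degree two for surfaces of general type, in any characteristic.

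In positive characteristic, the general results are due to Langer. He constructed the moduli spaces in \cite{La1}, \cite{La2} and extended O'Grady's method in \cite{La3}. The higher cohomology cannot be reached by reduction from characteristic zero. The surface need not lift, and even if it does, a lifting does not compute cohomology with $p$-torsion coefficients. Moreover, Bogomolov's inequality and generic smoothness fail, and affine spaces are not acyclic for $\Z/p$.

\subsection{The stabilization theorem}

Let $X$ be a connected smooth projective surface over an algebraically closed field $k$ of characteristic $p>0$, $H$ an ample divisor, $\xi$ a line bundle, and $r\ge2$. We write $\M_c$ for the stack of slope stable torsion free sheaves with rank $r$, determinant isomorphic to $\xi$, and $c_2=c$, and $M_c$ for its coarse moduli space. Let $\N_c\supset\M_c$ be the stack of all torsion free sheaves with these invariants and with $\mu_{\max}-\mu_{\min}\le|\mu(\xi)|$. The Hilbert scheme of points maps to it by
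\[
\iota\colon X^{[c]}\times B\Gm\lra\N_c,\qquad Z\longmapsto (I_Z\otimes\xi)\oplus\Oh_X^{\oplus (r-1)},
\]
where $\Gm$ scales the first summand.

\begin{MThm}
For every $m\ge0$, there is a $c_0$, such that for all $c\ge c_0$, all $i\le m$, and every finite abelian group $\Lambda$, the restriction maps
\[
H^i_{\text{\rm\'et}}(\M_c,\Lambda)\longleftarrow H^i_{\text{\rm\'et}}(\N_c,\Lambda)\stackrel{\iota^*}{\lra}H^i_{\text{\rm\'et}}(X^{[c]}\times B\Gm,\Lambda)
\]
are isomorphisms. Up to isomorphism, these groups do not depend on $c\ge c_0$. The same holds for every open substack between $\M_c$ and $\N_c$, e.g., for the stack of Gieseker semistable sheaves.
\end{MThm}

\begin{CorA}
Let $\ell\ne p$, and let $b_1,b_2$ be the $\ell$-adic Betti numbers of $X$. For $c\gg i$, the dimension of $H^i(M_c,\Q_\ell)$ is the coefficient of $t^i$ in
\[
\prod_{j\ge1}\frac{(1+t^{2j-1})^{b_1}(1+t^{2j+1})^{b_1}}{(1-t^{2j})^{b_2+1}(1-t^{2j+2})}.
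\]
If the determinant is fixed only up to algebraic equivalence, the series has to be multiplied by $(1+t)^{b_1}$.
\end{CorA}

If $r$ is prime to $\xi\cdot H$, then $M_c$ is the whole projective moduli space, and Corollary A is the stabilization predicted in \cite{CW}. In this case, we can say more.

\begin{CorB}
Assume that $r$ is prime to $\xi\cdot H$, and let $c\gg i$. Then, $H^i(M_c,\Lambda)\cong H^i(X^{[c]},\Lambda)$ for every finite abelian group $\Lambda$, and
\[
H^i(M_c,\Q_p)\cong\bigoplus_{a+2b=i}\textstyle\bigwedge^aH^1(X,\Q_p)\otimes\Sym^bH^2(X,\Q_p).
\]
The largest subspaces of $H^i(M_c,\Oh)$ and $H^i(X^{[c]},\Oh)$ on which Frobenius is bijective are isomorphic.
\end{CorB}

\begin{Rem}
i) The maps in the theorem are canonical. If the data are defined over a subfield, they are therefore Galois equivariant.

ii) The proof also works in characteristic zero. It does not give an explicit value for $c_0$. We make no claim about coarse moduli spaces which contain strictly semistable points.
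\end{Rem}

\subsection{The method}

We write a twist of a sheaf $E$ as an extension
\[
0\lra W\lra E(n)\lra A\lra0,
\]
where $W$ is a fixed bundle of rank $r$ and $A$ has rank one on an integral curve. This is the classical construction of Maruyama, which is also familiar from \cite{Laz}. We take $n$ just above the value at which $\chi(E(n))$ becomes positive, so that $n$ has order $\sqrt c$. The sheaves $A$ which occur then form a Brill--Noether locus of expected codimension $O(n)$ in a Jacobian whose dimension has order $n^2$. Such loci satisfy a Lefschetz theorem of the kind proved by Fulton and Lazarsfeld \cite{FL} and Debarre \cite{De}. The very special sheaves $A$ may give rise to very unstable $E$ and have to be discarded. Theorem \ref{Lef} says that the Lefschetz property survives their removal. This bounds the cohomology of $\M_c$ from above. The bound from below uses basic double links in the sense of Lazarsfeld and Rao \cite{LR}.

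The other ingredients are O'Grady's method of degenerating to sheaves which are not locally free (\cite{OG}, \cite{HL}, Chapter 9, \cite{La3}) and Hirschowitz's m\'ethode d'Horace \cite{Hir}. Relative Hilbert schemes of curves have been used for the stable cohomology of moduli of one-dimensional sheaves, e.g., in \cite{PSSZ}.

\subsection{Notation}

We replace $H$ by a very ample multiple and set $\Oh(1):=\Oh_X(H)$, $h:=H^2$, $K:=K_X$. For a torsion free sheaf $E$ of rank $s$, we put
\[
\mu(E):=\frac{c_1(E)\cdot H}{sh},\qquad \Delta(E):=2s\,c_2(E)-(s-1)c_1(E)^2=s^2\chi(\Oh_X)-\chi(E,E).
\]
On curves, slopes have their usual meaning. Regularity is meant in the sense of Castelnuovo and Mumford. We call $E$ \emph{$e$-stable}, if every torsion free quotient $E''$ with $0<\operatorname{rk}E''<s$ has $\mu(E'')>\mu(E)+e$.

We fix $m$ and a finite abelian group $\Lambda$. It suffices to treat the \emph{$\ell$-case}, in which $\Lambda$ is an $\ell$-group for a prime $\ell\ne p$, and the \emph{$p$-case}, in which it is a $p$-group. No constant below depends on $\Lambda$. All stacks are of finite type over $k$. We set
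\[
\HH(Y):=\bigoplus_{i\le m}H^i_{\text{\rm\'et}}(Y,\Lambda)
\]
and call a morphism an \emph{$m$-equivalence}, if it induces a bijection on $\HH$.

\section{Preliminaries}

This section contains the cohomological lemmas and the general position results on which the proof rests.

\subsection{Removing closed subsets}

A scheme has \emph{virtual dimension at least $v$}, if it is locally cut out by at most $N-v$ functions in a smooth variety of dimension $N$. For a stack, we apply this to a smooth atlas and subtract its relative dimension.

\begin{Lem}\label{Remove}
Let $Z$ be a closed subset of a stack $Y$. Then, $Y\setminus Z\to Y$ is an $m$-equivalence in each of the following cases.
\begin{itemize}
\item[\rm i)] $Y$ has virtual dimension at least $v$, and $\dim Z\le v-m-2$.
\item[\rm ii)] There is a smooth representable morphism $Y\to S$, such that $Z$ has codimension at least $m+2$ in every fiber.
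\end{itemize}
\end{Lem}

\begin{proof}
It suffices to show that the local cohomology sheaves $\mathcal H^i_Z(\Lambda)$ vanish for $i\le m+1$ on affine charts. We may assume that $\Lambda$ has prime order.

Ad i). Let $Y$ be cut out by $f_1,\dots,f_b$ in the smooth affine variety $\operatorname{Spec}R$ of dimension $N\ge v+b$. In the $\ell$-case, restriction to a principal closed subscheme lowers perverse degrees by at most one (\cite{BBD}, 4.1.10). So, $\Lambda_Y$ lies in perverse degrees $\ge v$. Its $!$-restriction to $Z$ then lies in ordinary degrees $\ge v-\dim Z$.

In the $p$-case, $R_{\rm perf}$ is flat over $R$ by Kunz's theorem. For an element $f$ of a perfect ring, the ideal $(f^{1/p^\infty})$ is flat (\cite{BS}, proof of Lemma 3.16). Hence, $(\Oh_Y)_{\rm perf}$ has flat dimension at most $b$ over $R$. A flat $R$-module has no local cohomology along $Z$ in degrees $<N-\dim Z$. Thus, $(\Oh_Y)_{\rm perf}$ has none in degrees $<v-\dim Z$. We conclude with the Artin--Schreier sequence for $(\Oh_Y)_{\rm perf}$.

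Ad ii). Let $d$ be the relative dimension and $g\colon Z\to S$ the projection. In the $\ell$-case, the local cohomology complex is $g^!\Lambda(-d)[-2d]$, which lies in degrees $\ge2(m+2)$. In the $p$-case, $\Oh_Y$ has depth at least $m+2$ along $Z$, by flatness, and we use the Artin--Schreier sequence again.
\end{proof}

Our stacks of sheaves are $\Gm$-gerbes over their rigidifications, by means of the scalar automorphisms. This replaces homotopy invariance in the $p$-case.

\begin{Lem}\label{Bundle}
Let $\T$ be a $\Gm$-gerbe and $V$ a vector bundle on it. In the $p$-case, assume that $V$ has weight $\pm1$. If $V^\circ\subset V$ is open with complement of codimension at least $m+2$ in every fiber, then $V^\circ\to\T$ is an $m$-equivalence.
\end{Lem}

\begin{proof}
By Lemma \ref{Remove}, ii), we may take $V^\circ=V$. The $\ell$-case is clear. Quasi-coherent sheaves of non-zero weight have no cohomology, so that $H^*(V,\Oh)=H^*(\T,\Oh)$. This gives the $p$-case.
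\end{proof}

Likewise, in the $p$-case, a $\Gm$-gerbe or a projective bundle has the same cohomology as its base.

\subsection{Cohomology with compact supports}

\begin{Lem}\label{Artin}
Let $P$ be an affine local complete intersection of pure dimension $n$, and $Y\subset P$ the zero scheme of a section of a vector bundle of rank $b$. Then, $H^i_c(Y,\Lambda)=0$ for $i<n-b$.
\end{Lem}

\begin{proof}
Assume that $\Lambda$ has prime order, and first let $b=0$. In the $\ell$-case, $\Lambda_P$ lies in perverse degrees $\ge n$, and the claim is Artin's vanishing theorem (\cite{BBD}, 4.1.2). In the $p$-case, let $D$ be the hyperplane at infinity in a projective closure $\overline P$. The groups $H^*_c(P,\Z/p)$ are computed by $1-F$ on $H^*(\overline P,\Oh(-D))$, $F$ being the Frobenius. Now, $F^e$ factorizes over the natural map $H^i(\Oh(-p^eD))\to H^i(\Oh(-D))$. The dual of this map is
\[
H^{-i}\bigl(\overline P,\omega^\bullet(D)\bigr)\lra H^{-i}\bigl(\overline P,\omega^\bullet(p^eD)\bigr),
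\]
and the direct limit of the targets is $H^{n-i}(P,\omega_P)$. For $i<n$, this limit vanishes, so that $F$ is nilpotent and $1-F$ is bijective.

In general, choose a bundle $V'$ whose sum with the given one is trivial. Replace $P$ by the total space of $V'$ and add the tautological section. This changes neither $Y$ nor $n-b$, so that we may assume that $Y$ is cut out by $b$ functions. Then, $P\setminus Y$ is a union of $b$ affine open subsets. By Mayer--Vietoris, $H^i_c(P\setminus Y,\Lambda)=0$ for $i\le n-b$, and the claim follows.
\end{proof}

\subsection{Torsion free sheaves in positive characteristic}

In the following statements, all ranks are at most $r$, and the implied constants depend only on $X$, $H$, $r$, and the indicated subscripts.

\begin{Facts}\label{Known}
{\rm i)} Torsion free sheaves with fixed numerical invariants and bounded $\mu_{\max}$ form a bounded family. The Gieseker semistable ones have a projective moduli space.

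{\rm ii)} If $E$ is slope semistable, then $\Delta(E)\ge-O(1)$.

{\rm iii)} If $E$ and $F$ are slope semistable with $\mu(F)\le\mu(E)+d$, then $\hom(E,F\otimes K)\le O_d(1)$.

{\rm iv)} The Quot scheme of quotients of length $l$ of a bundle of rank $s$ has dimension $l(s+1)$. Its fiber over a cycle $\sum l_x\cdot x$ has dimension $\sum(sl_x-1)$.

{\rm v)} In an irreducible flat family of torsion free sheaves of rank $r\ge2$, every component of the locus of non-locally free members has codimension at most $r-1$.

{\rm vi)} The stack of torsion free sheaves with fixed determinant has virtual dimension at least $-\chi(E,E)-h^1(\Oh_X)$ at $E$.
\end{Facts}

\begin{proof}
Parts i) and ii) are due to Langer (\cite{La1}, Theorems 4.2 and 3.2, and \cite{La2}). For iii), the sheaf $\mathcal Hom(E,F)$ need not be semistable, but its maximal slope is at most $\mu(F)-\mu(E)+O(1)$ (see \cite{La1} or \cite{GLSS}, Section 2.5). The number of sections of a torsion free sheaf is bounded in terms of its rank and maximal slope (\cite{La2}, Theorem 3.3). Part iv) is \cite{EL}, Theorem 1. For v), the singular points form the degeneracy locus of a two-term resolution. It has codimension at most $r+1$ and is finite over the base (\cite{HL}, Lemma 9.2.1). Part vi) is the usual count of obstructions (\cite{HL}, Section 2.2), a point of $\Pic(X)$ being locally cut out by $h^1(\Oh_X)$ equations. The arguments for iv)--vi) do not depend on the characteristic.
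\end{proof}

For a torsion free sheaf $F$, we define
\[
\nu(F):=\operatorname{length}(F^{\vee\vee}/F)-\#\operatorname{Supp}(F^{\vee\vee}/F).
\]
The sheaf $\mathcal Ext^1(F,\Oh_X)$ has the same local lengths as $F^{\vee\vee}/F$ and commutes with base change in flat families. Therefore, $\nu$ is upper semicontinuous.

\begin{Lem}\label{Colength}
If $F$ is $n$-regular and $F'\subset F$ has finite colength $l$, then $F'$ is $(n+l)$-regular.
\end{Lem}

\begin{proof}
We may assume $l=1$. As $F(n)$ is globally generated, $H^1(F'(n))=0$. Moreover, $H^2(F'(n-1))=H^2(F(n-1))=0$.
\end{proof}

\subsection{Interpolation}

We call a vector bundle $W$ \emph{balanced}, if it is slope semistable with trivial determinant and the Harder--Narasimhan slopes of its restriction to a general curve in $|H|$ lie in $[-h,h]$. A \emph{modification} of $E_0$ at $u$ points is the kernel of a surjection $E_0\to\bigoplus_{i=1}^uk(x_i)$, where the $x_i$ are distinct points at which $E_0$ is locally free. These modifications form an irreducible family.

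\begin{Lem}\label{Horace}
Given a bounded family of torsion free sheaves of rank $s$, there is a constant $\gamma$ with the following property. For every balanced bundle $W$, there is an $n(W)$, such that, for $E_0$ in the family and
\[
n\ge\max\bigl\{\,n(W),\ \sqrt{2u/(sh)}+\gamma\,\bigr\},
\]
the sheaf $W^\vee\otimes E$ is $n$-regular for a general modification $E$ of $E_0$ at $u$ points.
\end{Lem}

It will be essential that $\gamma$ does \textbf{not} depend on $W$.

\begin{proof}
Choose $a$, such that all $E_0(a)$ are globally generated, and set $\beta:=2g(H)-1+h$. For general $D\in|H|$, we have $H^1(D,W^\vee\otimes G)=0$ for every line bundle $G$ on $D$ of degree at least $\beta$. Choose $j_0=j_0(W)$, such that all $W^\vee\otimes E_0$ are $j_0$-regular and $u_j:=(j-a)h-\beta\ge0$ for $j\ge j_0$.

For $j>j_0$, pick a general $D_j\in|H|$, an injection $\Oh_{D_j}(-a)^{\oplus s}\to E_0|_{D_j}$, and $s$ general sets $P_1,\dots,P_s$ of $u_j$ points on $D_j$. At the points of $P_i$, take the quotient given by the $i$th coordinate. Starting with $E^{j_0}:=E_0$, we obtain modifications $E^j\subset E^{j-1}$ and exact sequences
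\[
0\lra E^{j-1}(j-1)\lra E^j(j)\lra G_j\lra0,
\]
where $G_j$ contains $\bigoplus_i\Oh_{D_j}(j-a)(-P_i)$ with finite colength. Inductively, $H^1(W^\vee\otimes E^j(j))=0$. Since $H^2$ is unaffected by the modifications, $W^\vee\otimes E^{n-1}$ is $n$-regular. This remains true if we omit some of the points. The number of points is $s\sum_{j_0<j<n}u_j$. It is at least $sh(n-\gamma)^2/2$ for a constant $\gamma$ depending only on $a$, $\beta$, and $h$, once $n$ is large compared with $j_0$. Semicontinuity concludes the proof.
\end{proof}

\subsection{A Bertini theorem for determinants}

For $f\in k[[x,y]]$, set $\tau(f):=\dim_kk[[x,y]]/(f,f_x,f_y)$. For a section of a line bundle on $X$, or for its curve of zeros $C$, we let $\tau$ be the sum of these local numbers. It is finite if and only if $C$ is a reduced curve. In that case, the $\delta$-invariant satisfies $\delta(C)\le\tau(C)$, because the conductor contains the partial derivatives and has colength $\delta(C)$ in $\Oh_C$.

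\begin{Prop}\label{Bertini}
Given $s$ and $\nu$, there are $\tau$ and $e$ with the following property. Let $F$ be torsion free with $\nu(F)\le\nu$ and $W$ locally free, both of rank $s$, such that $W^\vee\otimes F(-e)$ is globally generated. Then, the set of $\varphi\in\Hom(W,F)$ with $\tau(\det\varphi)>\tau$ has codimension at least $m+2$.
\end{Prop}

\begin{proof}
Let $B_t$ be the set of $(s\times s)$-matrices over $k[[x,y]]$ with $\tau(\det)>t$. By Nakayama's lemma, it is defined by closed conditions on the matrix modulo $\mathfrak m^{t+2}$. We claim that its codimension tends to infinity. Otherwise, an irreducible component of some $B_t$ would be contained in all of them. There would then be an integer $a$, prime to $p$, and a polynomial matrix $\varphi$ of degree $<a$, such that all matrices congruent to $\varphi$ modulo $\mathfrak m^a$ have $\tau(\det)=\infty$. But for distinct non-zero $\lambda_i$, the determinant of $\varphi+\operatorname{diag}(x^a+\lambda_iy^a)$ is a polynomial with square free leading form. It defines a reduced curve, a contradiction.

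Choose $t$ with $\operatorname{codim}B_t\ge m+4+s(\nu+1)$, and $e\ge\max\{t+2,2m+4\}$. The sections of $W^\vee\otimes F$ generate this sheaf modulo $\mathfrak m_x^{t+2}$ at any one point, and modulo $\mathfrak m_x^2$ at any $m+2$ points simultaneously. Every stalk is a submodule of colength at most $s(\nu+1)$ in the module of matrices. Letting $x$ vary, we see that all local numbers $\tau(\det\varphi)$ are at most $t$ for $\varphi$ outside codimension $m+2$.

The condition that $\det\varphi$ be singular at $x$ has codimension at least $3$, if $F$ is free at $x$. Indeed, corank one is one condition and the vanishing of the differential imposes two more, while corank two has codimension $4$. At the finitely many points where $F$ has colength one, the condition has codimension at least $1$. Thus, outside codimension $m+2$, the curve has at most $m+1$ singular points of these two kinds. There are at most $\nu$ other points, and we may take $\tau=t(m+1+\nu)$.
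\end{proof}

\section{Fundamental results on sheaves with large discriminant}

We show that a stable sheaf has almost the best possible regularity, unless it belongs to a subset of large codimension.

\subsection{Dimension estimates}

Let $\N_c(d)$ be the stack of torsion free sheaves with rank $r$, determinant $\xi$, $c_2=c$, and $\mu_{\max}-\mu_{\min}\le d$. The \emph{deficiency} of a constructible set $Y$ in a stack of sheaves with discriminant $\Delta$ is
\[
\df(Y):=\Delta-\dim Y.
\]
Results of the following kind are due to O'Grady \cite{OG} and Langer \cite{La3}. We include a proof of the version that we need. Its constants do not depend on $\xi$ or $c$.

\begin{Thm}\label{Dim}
{\rm i)} For $d,e\ge0$, the sheaves in $\N_c(d)$ which are not $e$-stable form a subset of deficiency at least $\Delta/(2r)-O_{d,e}(1)$.

{\rm ii)} For every $\vartheta$, there is a $\Delta_0$, such that, for $\Delta\ge\Delta_0$, every closed irreducible subset $Y\subset\M_c$ with $\df(Y)\le\vartheta$ contains a sheaf which is not locally free.

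{\rm iii)} The stack of slope semistable sheaves satisfies $\df(\N_c(0))\ge-O(1)$.
\end{Thm}

\begin{proof}
In rank one, iii) is clear. We assume it for all ranks $<r$.

Consider the sheaves $E$ which have a filtration $0=F_0\subset\dots\subset F_t=E$, $t\ge2$, whose quotients $E_i=F_i/F_{i-1}$ are slope semistable with given numerical invariants and $\mu(E_j)\le\mu(E_i)+d$ for $i<j$. The stack of extensions of $E_j$ by $F_{j-1}$ has dimension $-\chi(E_j,F_{j-1})+\ext^2(E_j,F_{j-1})$, and the last term is bounded by Facts \ref{Known}, iii). Adding up, we find that these sheaves form a set of deficiency at least
\begin{equation}\label{Filt}
-\sum_{i<j}\chi(E_i,E_j)-O_d(1).
\end{equation}

Ad i). Take a quotient which violates $e$-stability and refine by the Harder--Narasimhan filtrations of the quotient and the kernel. All slopes are $\mu(E)+O_{d,e}(1)$, and by Grothendieck's lemma (\cite{HL}, Lemma 1.7.9), only finitely many numerical types occur for given $c$. Set $r_i:=\operatorname{rk}E_i$, $k_i:=\Delta(E_i)/(2r_i)\ge-O(1)$, $\eta_{ij}:=c_1(E_j)/r_j-c_1(E_i)/r_i$, and $q:=\sum_{i<j}r_ir_j\eta_{ij}^2$. Then, $\sum k_i=(\Delta+q)/(2r)$, and Riemann--Roch gives
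\begin{align*}
-\sum_{i<j}\chi(E_i,E_j)&=\sum_i(r-r_i)k_i-\frac q2+\frac12\sum_{i<j}r_ir_jK\cdot\eta_{ij}+O(1)\\
&\ge\frac{\Delta}{2r}-\frac{r-1}{2r}\,q+\frac12\sum_{i<j}r_ir_jK\cdot\eta_{ij}-O(1).
\end{align*}
As the numbers $\eta_{ij}\cdot H$ are bounded, the Hodge index theorem bounds the sum of the two middle terms from below.

Ad ii). Suppose that all members of $Y$ are locally free. Let $D\in|aH|$ be a smooth curve, where $a$ is large in terms of $\vartheta$, and let $\Delta$ be large in terms of $a$. All members of the closure $\overline Y$ of $Y$ in $\N_c(2a)$ are locally free, too. Otherwise, the non-locally free ones would form a set of deficiency at most $\vartheta+r-1$, which meets $\M_c$, by i).

\emph{Some $F\in Y$ has a restriction to $D$ which is not stable.} By i), the image of $Y$ in the projective moduli space has a boundary of arbitrarily large codimension. Cutting with general hyperplanes, we find a complete subvariety of this image whose dimension exceeds that of the moduli space of stable bundles on $D$. If all restrictions were stable, there would be a non-constant family $\mathcal E$ in $Y$ over a smooth complete curve $B$, such that $\mathcal E|_{B\times D}$ is the pullback of a stable bundle $G$. (The gerbe splits over $B$ by Tsen's theorem.) The extensions of a bundle from $B\times jD$ to $B\times(j+1)D$ are permuted transitively by
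\[
H^1\bigl(B\times D,\mathcal End(G)(-jD)\bigr)=H^1\bigl(D,\mathcal End(G)(-jD)\bigr).
\]
So, by induction, $\mathcal E|_{B\times jD}$ is a pullback from $jD$ for every $j$. For $j\gg0$, an isomorphism $\mathcal E_b|_{jD}\cong\mathcal E_{b'}|_{jD}$ lifts to a non-zero map on $X$, which is an isomorphism by stability. This is a contradiction.

Now, choose an exact sequence $0\to G'\to F|_D\to G''\to0$ of non-zero bundles with $\mu(G')\ge\mu(G'')$, and set $F':=\ker(F\to G'')$. We get
\[
0\lra G''(-D)\lra F'|_D\lra G'\lra0,\qquad \ker(F'\to G')=F(-D).
\]
The Quot scheme $R$ of $F'|_D$ has dimension at least $\chi(G''(-D),G')\ge(D^2-K\cdot D)/2$ at the point $G'$. Sending a quotient $G$ to $\ker(F'\to G)(D)$ defines a morphism $R\to\N_c(2a)$ which maps $G'$ to $F$. Embed an atlas near $F$ into a smooth variety with the same tangent space. There, $\overline Y$ has codimension at most $\ext^1(F,F)-1-\dim Y\le\vartheta+O(1)$. Hence, the preimage of $\overline Y$ in $R$ has a component $R'$ of dimension $>r^2$, if $a$ is large.

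All quotients in $R'$ are locally free on $D$, because their kernels are locally free on $X$. For $x\in D$, we thus get a morphism from the complete variety $R'$ to a Grassmannian of the fiber $F'(x)$. By the rigidity lemma, a curve which is contracted for one $x$ is contracted for all $x$, and this is impossible. So, $\dim R'\le r^2/4$, a contradiction.

Ad iii). Let $Y$ be as in ii). Choose a component of its non-locally free locus, and let $l\ge1$ be the length of $E^{\vee\vee}/E$ for its general member $E$. Let $Y'\subset\M_{c-l}$ be the closure of the set of double duals of the general members. By Facts \ref{Known}, iv) and v),
\[
\df(Y')\le\df(Y)-(l-1)(r-1).
\]
Repeating this, we obtain a chain
\begin{equation}\label{Chain}
Y=Y_0,\ Y_1,\ \dots,\ Y_t
\end{equation}
along which the deficiency does not increase and whose last member has discriminant $<\Delta_0$. Up to twisting by line bundles, the stable sheaves with $\Delta<\Delta_0$ form a bounded family, so that $\df(Y_t)\ge-O_\vartheta(1)$. Taking $\vartheta=0$ proves iii) for the stable locus. The rest is covered by i) and Facts \ref{Known}, ii).
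\end{proof}

\subsection{Regularity outside large codimension}

From now on, $\xi$ is fixed, and constants may depend on $X$, $H$, $r$, $\xi$, and $m$.

\begin{Prop}\label{Reg}
For every $\vartheta$, there is a constant $\gamma_1$ with the following property. If $W$ is balanced of rank $r$, $c$ is large in terms of $W$, and $n\ge\sqrt{2c/(rh)}+\gamma_1$, then the sheaves $E\in\M_c$ for which $W^\vee\otimes E$ is not $n$-regular form a closed subset of deficiency $>\vartheta$.
\end{Prop}

\begin{proof}
Let $Y$ be closed and irreducible with $\df(Y)\le\vartheta$. We have to find one $E\in Y$ for which $W^\vee\otimes E$ is $n$-regular. Consider a step $Y_j,Y_{j+1}$ of length $l$ in the chain (\ref{Chain}). By properness of the relative Quot scheme, every member of $Y_{j+1}$ contains a member of $Y_j$ with colength $l$.

Call the step \emph{free}, if the deficiency does not drop. In that case, $l=1$, and the fibers of $E\mapsto E^{\vee\vee}$ have the maximal dimension $r+1$. Since $Y_j$ is closed, it then contains every modification at one point of every member of $Y_{j+1}$. In any other step, the deficiency drops by at least $\max\{1,l-1\}\ge l/2$. So, the lengths of the non-free steps add up to $O_\vartheta(1)$, and the number $u$ of free steps is at most $c+O(1)$.

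Pick $E_0\in Y_t$. It lies in a bounded family depending only on $\vartheta$. Descend along the chain from $E_0$ to a sheaf $E\in Y$. In each free step, choose the point and the quotient generally, and away from the points used before. Then, $E$ has colength $O_\vartheta(1)$ in a general modification of $E_0$ at $u$ points. Lemmas \ref{Horace} and \ref{Colength} give the claim.
\end{proof}

\subsection{Auxiliary bundles}

\begin{Lem}\label{Aux}
For every $B\ge0$, there are $B$-stable balanced bundles $W$ of rank $r$ with $c_2(W)$ in any given residue class modulo $h$.
\end{Lem}

\begin{proof}
Let $Z$ consist of many points, and take a component through $I_Z\oplus\Oh_X^{\oplus(r-1)}$ of the stack of slope semistable sheaves with trivial determinant. By Facts \ref{Known}, vi), and Theorem \ref{Dim}, i), its general member is $(B+1)$-stable. By openness, it is also semistable on a general curve in $|H|$. Let $W_0$ be its double dual.

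On a smooth curve in $|H|$, choose line bundle quotients $W_0\to G_1$, with kernel $W_1$, and $W_1^\vee\to G_2$. Let $W$ be the dual of the kernel of the second map. Then, $\det W\cong\Oh_X$ and $W_0(-1)\subset W\subset W_0(1)$, so that $W$ is $B$-stable and balanced. The degree of $G_2$ may be any large integer, and $c_2(W)-\deg G_2$ does not depend on it.
\end{proof}

\section{Sheaves on curves}

\subsection{The basic definitions}\label{Const}

We fix some constants, in the following order.
\begin{itemize}
\item $\vartheta:=m+2+r^2\chi(\Oh_X)+h^1(\Oh_X)$. By Facts \ref{Known}, vi), and Lemma \ref{Remove}, removing a closed subset of deficiency at least $\vartheta$ from an open substack of sheaves of rank $r$ and determinant $\xi$ is an $m$-equivalence.
\item $\tau_1$ is the number $\tau$ of Proposition \ref{Bertini} for $s=1$ and $\nu=0$.
\item $\nu_0\ge2m+2+\tau_1^2$ is so large that the sheaves $E\in\M_c$ with $\nu(E)>\nu_0$ form a set of deficiency at least $\vartheta$. This is possible, as the stable sheaves of colength $l$ in their double duals have deficiency at least $(r-1)l-O(1)$.
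\item $\tau_0\ge\tau_1$ and $e_1\ge1$ satisfy Proposition \ref{Bertini} for $\nu_0$ and all $s\le4r$.
\item $N_0:=\nu_0+\tau_0^2$.
\end{itemize}

For $L=\xi(n)$, let $U\subset|L|$ be the open set of curves with $\tau\le\tau_0$, and $g$ their arithmetic genus. If $C=C_1+C_2\in|L|$ with $1\le d:=C_1\cdot H\le C_2\cdot H$, the Hodge index theorem yields
\[
C_1\cdot C_2\ge L\cdot C_1-d^2/h\ge d\,\bigl(n/2-O(1)\bigr).
\]
For reduced $C$, we also have $C_1\cdot C_2\le\delta(C)$. We always take $n$ large, so that \textbf{all curves in $U$ are integral}.

Let $\J=\J(L,\chi)$ be the stack of sheaves $A$ with Euler characteristic $\chi$ which are torsion free of rank one on a curve of $U$. It is a $\Gm$-gerbe over the compactified Jacobian $J$, which is projective over $U$ \cite{AK}. By \cite{AIK}, the morphism $J\to U$ is flat, and its fibers $J_C$ as well as the Hilbert schemes $C^{[N]}$ are integral local complete intersections of dimension $g$ and $N$, respectively. Twisting by $\Oh(1)$ identifies $\J(L,\chi)$ with $\J(L,\chi+L\cdot H)$.

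\begin{Lem}\label{Fibers}
For $C\in U$, the fibers of $C^{[N]}\to\Sym^NC$ have dimension at most $\tau(C)^2$.
\end{Lem}

\begin{proof}
Let $\widetilde\Oh$ be the normalization and $\mathfrak c$ the conductor. For the ideals $I$ in a fiber, there are finitely many possibilities for $I\widetilde\Oh$. Since $\mathfrak cI\subset I\subset I\widetilde\Oh$, the ideal $I$ is then determined by a subspace of a vector space of dimension $2\delta(C)$.
\end{proof}

For a vector bundle $W$ on $X$, let $Q(W)$ be the space of pairs which consist of a sheaf $A\in\J$ and a non-zero element of
\[
\Ext^1_X(A,W)=\Hom_C(A,V),\qquad V:=(W\otimes L)|_C.
\]
This is a relative Quot scheme, so that it is projective over $U$. A non-zero map $A\to V$ is injective. Hence, the extension $0\to W\to F\to A\to0$ does not split over any non-zero subsheaf of $A$, and $F$ is torsion free. Conversely, if $F$ is torsion free and $\varphi\colon W\to F$ has its determinant curve in $U$, then the cokernel is pure of rank one on that curve, and the extension does not split. Thus, $Q(W)$ also parameterizes such pairs $(F,\varphi)$. We set
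\[
\kappa:=\chi_X(A,W)=-\chi_C(A,V).
\]

\subsection{A Lefschetz theorem}

\begin{Thm}\label{Lef}
Let $\Sigma\subset J$ be a closed subset and $u\ge0$ an integer, such that
\[
g-\kappa-u\ge m+2+\tau_0^2
\]
and all non-empty fibers of $\Sigma\to U$ have dimension at most $u-m-2$. Let $Q(W)^\circ$ and $\J^\circ$ be the preimages of $J\setminus\Sigma$. Then, $Q(W)^\circ\to\J^\circ$ is an $m$-equivalence.
\end{Thm}

\begin{proof}
Embed $J$ into a projective space. In the first two steps, we fix $C\in U$ and an intersection $T\subset J_C$ of $u$ arbitrary hyperplanes. For a bundle $V$ on $C$, let $Q_T(V)$ be the projective scheme of subsheaves $A\subset V$ whose class lies in $T$.

\emph{Step 1. Let $V\subset V'$ be bundles of rank $s$, such that $V'/V\cong k(x)$ for a smooth point $x$, and $g+\chi_C(A,V)-u\ge m+2+\tau_0^2$. Then, $Q_T(V)\subset Q_T(V')$ is an $m$-equivalence.}

Choose a line bundle $G$ of very large degree and an injection $V'\subset G^{\oplus s}$ which is bijective at $x$ and at the singular points of $C$. We may arrange that the first coordinate induces the quotient $V'\to k(x)$. Let $P$ be the scheme of subsheaves $A\subset G^{\oplus s}$, $A\in J_C$, whose first coordinate does not vanish at $x$. As $\Ext^1_C(A,G)=0$, the first coordinate turns $P$ into a vector bundle over a Hilbert scheme $Y_0:=(C\setminus x)^{[N]}$, and
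\[
\dim P=g-1+\chi_C(A,G^{\oplus s}).
\]
The complement $\Omega:=Q_T(V')\setminus Q_T(V)$ is cut out in $P$ by the $u$ hyperplanes and by the vanishing of $A\to G^{\oplus s}/V'$. So, it is the zero scheme of a section of a bundle of rank $u+\chi_C(A,G^{\oplus s})-\chi_C(A,V')$.

The scheme $Y_0$ is projective over the affine variety $\Sym^N(C\setminus x)$, with fibers of dimension at most $f:=\tau_0^2$. A general hypersurface of degree $>N$ contains no component of $Y_0$ and no positive dimensional component of any fiber, since containing a given curve imposes more than $N$ conditions. Cutting $f$ times, we get
\[
Y_0\supset Y_1\supset\dots\supset Y_f\supset Y_{f+1}:=\varnothing,
\]
where $Y_f$ is finite over the base. Each $Y_j\setminus Y_{j+1}$ is empty or an affine local complete intersection of pure dimension $N-j$. Applying Lemma \ref{Artin} over these strata gives
\[
H^i_c(\Omega,\Lambda)=0\quad\text{for}\quad i<g+\chi_C(A,V)-u-f.
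\]
This includes all $i\le m+1$, as required.

\emph{Step 2.} Embed $W$ as a subbundle into $W_1:=\Oh(b)^{\oplus b'}$ with $b\gg0$, and set $V:=(W\otimes L)|_C$, $V_1:=(W_1\otimes L)|_C$. By Step 1, the inclusions $Q_T(V)\subset Q_T(V(ax))$ and $Q_T(V_1)\subset Q_T(V_1(ax))$ are $m$-equivalences. For $a\gg0$, $Q_T(V(ax))\subset Q_T(V_1(ax))$ is a linear embedding of projective bundles over $T$ of fiber dimension $>m$. Hence, $Q_T(V)\subset Q_T(V_1)$ is an $m$-equivalence.

\emph{Step 3.} Let $S$ be the space of pairs $(C,\sigma)$, where $C\in U$ and $\sigma$ is a $u$-tuple of hyperplanes whose intersection $T$ with $J_C$ misses $\Sigma$. This is an open condition. Let $I(W)\to S$ be the proper morphism with fibers $Q_T(V)$. By Step 2 and proper base change, $I(W)\to I(W_1)$ is an $m$-equivalence.

On the other hand, $I(W)$ is open in the bundle over $Q(W)^\circ$ whose fiber consists of all $u$-tuples of hyperplanes through $A$. The tuples which also pass through a point of $\Sigma\cap J_C$ have codimension at least $m+2$. By Lemma \ref{Remove}, ii), and the projective bundle formula, $\HH(Q(W)^\circ)$ is a direct summand of $\HH(I(W))$. The same holds for $W_1$, with compatible splittings. So, $Q(W)^\circ\to Q(W_1)^\circ$ is an $m$-equivalence. Finally, $Q(W_1)$ is the complement of the zero section in a bundle of weight $-1$ and large rank on $\J$, and Lemma \ref{Bundle} applies.
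\end{proof}

\subsection{The case of rank one}

Write $\Hi_N:=X^{[N]}\times B\Gm$. For any $b$, this is the stack of the sheaves $I_Z\otimes\xi(b)$ with $Z$ of length $N$. For $L=\xi(n)$ and $\chi=\chi(L)-\chi(\Oh_X)-N$, the space $Q(\Oh_X)$ parameterizes sections of $I_Z\otimes L$, i.e., it is the relative Hilbert scheme $\{\,Z\subset C\mid C\in U\,\}$. Here, $g-\kappa=N+1$.

\begin{Prop}\label{RankOne}
There is an $e_0$, such that both projections
\[
\Hi_N\longleftarrow Q(\Oh_X)\lra\J
\]
are $m$-equivalences, whenever $N\ge N_0$ and $n\ge\sqrt{2N/h}+e_0$.
\end{Prop}

We call such pairs $(N,n)$ \emph{admissible}.

\begin{proof}
For the second projection, apply Theorem \ref{Lef} with $\Sigma=\varnothing$ and $u=0$.

Let $G\subset X^{[N]}$ be the open set where $\nu(I_Z)\le\nu_0$ and $I_Z\otimes\xi$ is $(n-e_1)$-regular. Over $G$, the first projection is an $m$-equivalence, by Proposition \ref{Bertini} and Lemma \ref{Bundle}. The scheme $Q(\Oh_X)$ is cut out by $N$ local equations in $X^{[N]}\times U$ and has dimension $\dim U+N$. By Lemma \ref{Remove}, it remains to show that every closed irreducible subset $Y$ of codimension at most $m+1$ in $X^{[N]}$ or in $Q(\Oh_X)$ has a point with $Z\in G$.

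Set $j:=N-\nu_0$. If $e_0$ is large, then by Lemmas \ref{Horace} and \ref{Colength}, every $Z$ which contains $j$ general points of $X$ lies in $G$. We will find such a $Z$ in $Y$. We use the following remark: If $S$ is a projective variety, then a closed irreducible subset of $S^N$ of codimension at most $\nu_0$ surjects onto $S^j$ under some coordinate projection. Indeed, adjoin the coordinates one at a time. All but at most $\nu_0$ of them raise the dimension of the image by $\dim S$.

Let $Y\subset X^{[N]}$. The subschemes supported at $i$ points form a stratum of dimension $N+i$ on which the Hilbert--Chow morphism has fibers of dimension $N-i$. So, the image of $Y$ in $\Sym^NX$ has codimension at most $2m+2$, and the remark applies.

Let $Y\subset Q(\Oh_X)$. Its image in $U$ has codimension at most $m+1$. By the definition of $\tau_1$, the curves with $\tau\le\tau_1$ form a dense open subset $Y'$ of this image. For large $e_0$, we have $\dim Y'\ge\dim|L|-m-1\ge j$. As $|L|$ has no base points, some $C\in Y'$ passes through $j$ given general points of $X$. The fiber of $Y$ over $C$ has codimension at most $m+1$ in $C^{[N]}$. By Lemma \ref{Fibers}, its image in $\Sym^NC$ has codimension at most $\nu_0$. By the remark, it contains a cycle through the given points.
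\end{proof}

\begin{Cor}\label{Link}
Let $\G$ be a family of sheaves $I_Z\otimes\xi(b)$ over a stack $\T$, with $Z$ of length $N$. Let $\Oh(-a)\to\G$ be a section whose curves of zeros lie in $U$, and assume that $(N,a+b)$ is admissible. Then, the maps $\HH(\Hi_N)\to\HH(\T)$ and $\HH(\J)\to\HH(\T)$, defined by $\G$ and by the cokernel of the section, have the same image.\qed
\end{Cor}

\begin{Cor}\label{Period}
For $N\ge N_0$, the finite graded group $\HH(\Hi_N)$ depends, up to isomorphism, only on $N$ modulo $h$.
\end{Cor}

\begin{proof}
For all large $n$, both $(N,n)$ and $(N+\xi\cdot H+nh,n)$ are admissible, and they lead to isomorphic stacks $\J$.
\end{proof}

\subsection{Very special sheaves}

\begin{Prop}\label{Special}
There is a constant $\gamma_2$ with the following property. Let $W$ be balanced of rank $r$, $L=\xi(n)$ with $n$ large in terms of $W$, $\chi\ge0$, and $C\in U$. Then, for every integer $v\ge0$,
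\[
\dim\bigl\{\,A\in J_C\mid\ext^1_X(W,A)>rv+\gamma_2n\,\bigr\}<g-v.
\]
\end{Prop}

\begin{proof}
Write $\beta(A):=\ext^1_X(W,A)=h^1(W^\vee\otimes A)$. The constants in $O(n)$ will not depend on $W$.

Let $b$ be maximal with $(b+1)h<L\cdot H$. For $j=0,\dots,b$, choose a general $D_j\in|H|$ and $(j+1)h+1$ points of $C\cap D_j$. Let $Z$ be the union of all these points. They are smooth points of $C$. A section of $W(j)|_{D_j}$ with $(j+1)h+1$ zeros vanishes. So, a section of $W(b)\otimes I_Z$ is successively divisible by $D_b,\dots,D_0$, and is therefore zero. For $A_0:=\Oh_C(b)(-Z)$, it follows that
\[
h^0(W\otimes A_0)\le h^1\bigl(X,W(b)\otimes L^{-1}\bigr),
\]
and the right-hand side is bounded independently of $n$. Moreover, $\deg A_0=hn^2/2+O(n)=g+O(n)$. By Serre duality, $\omega_C\otimes A_0^{-1}$ is a line bundle of degree $g+O(n)$ with $\beta\le n$. Adding a smooth point lowers $\beta$ by an amount between $0$ and $r$. Hence, a general line bundle of any degree $\ge g-1-\tau_0$ has $\beta\le\gamma_2n$, for a suitable constant $\gamma_2$.

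Now, let $S_0\subset J_C$ be closed and irreducible of dimension at least $g-v$, with $\beta\ge t$ on it. Define $S_{i+1}$ as the closure of the set of sheaves $A(x)$, where $A\in S_i$ and $x$ is a smooth point. Then, $\beta\ge t-ri$ on $S_i$. For some $i\le v$, we have $\dim S_{i+1}=\dim S_i$. This forces $S_i(x)=S_{i+1}$ for all $x$, so that $S_i$ is invariant under $\Pic^0(C)$. A sheaf $A\in S_i$ contains a line bundle $A'$ of colength at most $\delta(C)\le\tau_0$: at each singular point, take an element of $A$ which generates $A\widetilde\Oh$. For general $G\in\Pic^0(C)$, we obtain
\[
t-rv\le\beta(A\otimes G)\le\beta(A'\otimes G)\le\gamma_2n.\qedhere
\]
\end{proof}

\section{The proof of the main theorem}

Let $c$ be large. By Theorem \ref{Dim}, i), all open substacks between $\M_c$ and $\N_c$ have the same $\HH$. We first prove that $\iota^*$ is surjective and then bound the order of $\HH(\M_c)$.

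\subsection{The lower bound}

Let $\T$ be a $\Gm$-gerbe and $\F$ a flat family over $\T$ of torsion free sheaves of rank $s\le4r$, with $\nu\le\nu_0$ and determinant of the form $\xi(b)$. In the $p$-case, we assume that $\F$ has weight one. Let $a$ be a large integer, such that all members of $\F$ are $(a-e_1)$-regular.

Let $W$ be a direct sum of $s$ line bundles, each equal to $\Oh(-a)$ or $\Oh(-a-1)$, and let $W'$ be obtained by omitting one of them. In the bundle with fibers $\Hom(W,F)$, let $\T_W$ be the open substack where the determinant curve lies in $U$. In the bundle with fibers $\Hom(W',F)$, let $\T_{W'}$ be the open substack of injections with torsion free cokernel.

Restriction maps $\T_W$ to $\T_{W'}$. Indeed, $F/W'$ is an extension of $A=F/W$ by $W/W'$. It does not split, because $F(a-1)$ is globally generated, and so it is torsion free. By Proposition \ref{Bertini} and Lemma \ref{Bundle}, both $\T_W\to\T$ and $\T_{W'}\to\T$ are $m$-equivalences. The family $\F/W'$ of sheaves of rank one therefore defines a map
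\[
\HH(\Hi_N)\lra\HH(\T_{W'})=\HH(\T).
\]
For $W'=\Oh(-a)^{\oplus(s-1)}$, we denote its image by $R_a(\F)$. The map is compatible with pullback in $\T$.

In the next lemma, \emph{the pairs involved} are the pairs $(N,n)$ to which the proof applies Corollary \ref{Link}. We will check their admissibility afterwards. In the $p$-case, we take $\T=T\times B\Gm$ when adding constant summands to $\F$, and give them weight one. In the $\ell$-case, they have weight zero.

\begin{Lem}\label{Moves}
Fix $e$, such that $\Oh(e-e_1)$ is $0$-regular and $h^0(\Oh(e))\ge m+2$. If the pairs involved are admissible and $\xi(b+sa)\cdot H>eh$, then
\begin{itemize}
\item[\rm i)] $R_a(\F)=R_{a+1}(\F)$;
\item[\rm ii)] $R_a(\F\oplus\Oh(e-a))=R_a(\F)$, for $s<4r$.
\end{itemize}
\end{Lem}

\begin{proof}
Ad i). We change one summand of $W'$ at a time. Let $W=W''\oplus\Oh(-a)\oplus\Oh(-a-1)$. Over $\T_W$, each of the families $\F/(W''\oplus\Oh(-a))$ and $\F/(W''\oplus\Oh(-a-1))$ has a section with cokernel $\F/W$. By Corollary \ref{Link}, they define the same image.

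Ad ii). Let $W=W'\oplus\Oh(-a)=\Oh(-a)^{\oplus s}$. Let $\T'$ parameterize a point of $\T_W$ together with a non-zero map $\psi\colon\Oh(-a)\to\Oh(e-a)$. Then, $\T'\to\T$ is an $m$-equivalence. Set $\G:=\F/W'$, and let $\varphi\colon\Oh(-a)\to\G$ be the remaining section. Its curve is integral of degree $>eh$, so that $\varphi$ and $\psi$ have no common divisor. Hence,
\[
\G^+:=\operatorname{coker}\bigl((\varphi,\psi)\colon\Oh(-a)\lra\G\oplus\Oh(e-a)\bigr)
\]
is a family of torsion free sheaves. It is a quotient of $\F\oplus\Oh(e-a)$ by $\Oh(-a)^{\oplus s}$, so that it defines the image $R_a(\F\oplus\Oh(e-a))$. The section $\Oh(e-a)\to\G^+$ has the same cokernel as $\varphi$, and we conclude with Corollary \ref{Link}. In the $p$-case, we first have to twist $\G^+$ by a line bundle from $\T$ in order to get an honest section. This does not change the images, because $\HH(\Hi_N)=\HH(X^{[N]})$ and $\HH(\J)=\HH(J)$ in that case.
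\end{proof}

\begin{Prop}\label{Lower}
For large $c$, the map $\iota^*\colon\HH(\N_c)\to\HH(\Hi_c)$ is surjective.
\end{Prop}

\begin{proof}
Let $\T\subset\Hi_c$ and $\N_c'\subset\N_c$ be the open substacks where $\nu\le\nu_0$. Both inclusions are $m$-equivalences. Let $\F$ be the family $I_Z\otimes\xi$ on $\T$, and set $\rho:=r-1$. In the $p$-case, the weights of the summands of $\F\oplus\Oh^{\oplus\rho}$ do not affect $\iota^*$, because $\HH(\Hi_c)=\HH(X^{[c]})$. For $a\gg0$, the construction of $R_a$ applies to the universal family on $\N'_c$, so that the image of $\iota^*$ contains $R_a(\F\oplus\Oh^{\oplus\rho})$. Since $R_a(\F)=\HH(\T)$, it suffices to verify, for $t\gg0$, the equalities
\begin{align*}
R_{t+e}(\F)&=R_{t+e}\bigl(\F\oplus\Oh(-t)^{\oplus3\rho}\bigr)=R_{3t+e}\bigl(\F\oplus\Oh(-t)^{\oplus3\rho}\bigr)\\
&=R_{3t+e}\bigl(\F\oplus\Oh(-t)^{\oplus3\rho}\oplus\Oh(-3t)^{\oplus\rho}\bigr)\\
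&\stackrel{(*)}{=}R_{3t+e}\bigl(\F\oplus\Oh^{\oplus\rho}\oplus\Oh(-2t)^{\oplus3\rho}\bigr)\\
&=R_{2t+e}\bigl(\F\oplus\Oh^{\oplus\rho}\oplus\Oh(-2t)^{\oplus3\rho}\bigr)=R_{2t+e}\bigl(\F\oplus\Oh^{\oplus\rho}\bigr).
\end{align*}

For $(*)$, take three sections of $\Oh(t)$ without common zero. Their Koszul complex gives exact sequences
\[
0\to G\to\Oh(-t)^{\oplus3}\to\Oh\to0,\qquad0\to\Oh(-3t)\to\Oh(-2t)^{\oplus3}\to G\to0.
\]
An extension is joined to the split one by a family over $\Pe^1$. So, both $\Oh(-t)^{\oplus3}\oplus\Oh(-3t)$ and $\Oh\oplus\Oh(-2t)^{\oplus3}$ are joined to $\Oh\oplus G\oplus\Oh(-3t)$ by families of $(3t+e-e_1)$-regular bundles. All constant sections of $\T\times\Pe^1$ induce the same map on cohomology, and $(*)$ follows.

The other equalities are repeated applications of Lemma \ref{Moves}. In each of them, the sheaves of rank one are quotients $F/W'$, where
\[
F=(I_Z\otimes\xi)\oplus\bigoplus_i\Oh(-t_i),\qquad0\le t_i\le a,\qquad t\le a\le3t+e.
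\]
Their length $N$ is the term of degree two in $c(F(a))/c(W'(a))$, and $W'(a)$ is a sum of copies of $\Oh$ and $\Oh(-1)$. Thus, $N\ge c\ge N_0$ and $N=c_2(F(a))+O(t)$, with constants which may depend on $c$. The bundle $L=\xi(n)$ is a bounded twist of $\det F(a)$, so that $t\le n=O(t)$ and
\[
\frac{hn^2}2-N=\ch_2(F(a))+O(t)\ge\frac{ht^2}2-O(t).
\]
Therefore, $n-\sqrt{2N/h}$ tends to infinity with $t$, and all pairs involved are admissible.
\end{proof}

\subsection{The upper bound}

Set
\[
n:=\bigl\lceil\sqrt{2c/(rh)}\,\bigr\rceil+\gamma_3,\qquad L:=\xi(rn),
\]
and write $F:=E(n)$ for a sheaf $E$ with the invariants $(r,\xi,c)$. We fix the integer $\gamma_3\ge\gamma_1+e_1$ so large that $\chi(F)\ge n$ for all large $c$. Note that $\ch_2(F)=O(n)$ and $\chi(F)=O(n)$.

\begin{Prop}\label{Upper}
There is a constant $B$ with the following property. If $W$ is a $B$-stable balanced bundle of rank $r$ and $c$ is large in terms of $W$, then $\HH(\M_c)$ embeds, as a graded group, into $\HH(\J(L,\chi))$, where $\chi:=\chi(F)-\chi(W)$.
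\end{Prop}

\begin{proof}
The constants $\gamma_i$ and those in $O(\cdot)$ will not depend on $B$ or $W$. Numbers which depend only on $W$ are at most $n$, once $c$ is large. In particular, $0\le\chi=O(n)$, and $\kappa=r(\chi+K\cdot L)=O(n)$.

\emph{Step 1: Discarding the very special sheaves.} Set $u:=g-\kappa-m-2-\tau_0^2$. This is positive, since $g$ has order $n^2$. By Proposition \ref{Special}, there is a constant $\gamma_4\ge1$, such that
\[
\Sigma:=\bigl\{\,A\in J\mid\ext^1_X(W,A)>\gamma_4n\,\bigr\}
\]
has fibers of dimension at most $\min\{u,g\}-m-2$. By Theorem \ref{Lef} and Lemma \ref{Remove}, i),
\begin{equation}\label{QJ}
\HH(Q(W)^\circ)\cong\HH(\J^\circ)\cong\HH(\J).
\end{equation}

\emph{Step 2: The sheaves which occur.} Let $\mathfrak O$ be the stack of torsion free sheaves $E$ with the invariants $(r,\xi,c)$ for which
\[
\mu_{\min}(F)\ge B\qquad\text{and}\qquad\ext^1(W,F)\le(\gamma_4+1)n.
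\]
These are open conditions, and $\mathfrak O$ is of finite type. For $(F,\varphi)\in Q(W)^\circ$, the second condition follows from the sequence $0\to W\to F\to A\to0$. The first one holds, because $W$ maps generically onto every quotient of $F$, $W$ is $B$-stable, and $\mu(F)\ge B$. So, we have a morphism $Q(W)^\circ\to\mathfrak O$.

\emph{Step 3: For large $B$, the complement of the stable locus in $\mathfrak O$ has deficiency at least $\vartheta$.} By Theorem \ref{Dim}, i), we need only look at sheaves which are not slope semistable. Let $F_1\subset\dots\subset F_t=F$ be the Harder--Narasimhan filtration, with quotients $E_i$ of ranks $r_i$ and slopes $m_1>\dots>m_t\ge B$. Then, $m_1\ge n-O(1)$, and all $m_i$ are $O(n)$. Write
\[
c_1(E_i)=r_im_iH+\zeta_i,\quad\zeta_i\cdot H=0,\qquad z:=-\sum_i\zeta_i^2\ge0,\qquad y_i:=\ch_2(E_i).
\]
The class $\sum\zeta_i$ depends only on $\xi$, so that $\sum_{i<j}\zeta_i\cdot\zeta_j=z/2+O(1)$. By Riemann--Roch,
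\begin{equation}\label{RR}
-\sum_{i<j}\chi(E_i,E_j)=h\sum_{i<j}r_ir_jm_im_j+\frac z2-\sum_{i<j}r_iy_j-\sum_jr_j\ch_2(F_{j-1})+O(n+\sqrt z).
\end{equation}
Facts \ref{Known}, ii), and the Hodge index theorem give $y_j\le hr_jm_j^2/2+O(1)$, whence
\[
\sum_{i<j}r_iy_j\le\frac h2\sum_{i<j}r_ir_jm_im_j+O(1).
\]
If $B>\mu(K)$, then $\Ext^2(W,F_{j-1})=\Hom(F_{j-1},W\otimes K)^\vee=0$. Therefore,
\[
\chi(W,F/F_{j-1})\ge-\ext^1(W,F/F_{j-1})\ge-\ext^1(W,F)\ge-O(n).
\]
This means $\ch_2(F/F_{j-1})\ge-O(n+\sqrt z)$. As $\ch_2(F)=O(n)$, we find $\ch_2(F_{j-1})\le O(n+\sqrt z)$. Inserting these estimates into (\ref{RR}), we obtain
\[
-\sum_{i<j}\chi(E_i,E_j)\ge\frac h2m_1m_t+\frac z2-O(n+\sqrt z)\ge\frac h4Bn-O(n).
\]
We fix $B$ so large that the right-hand side is at least $n$. The claim now follows from (\ref{Filt}).

\emph{Step 4: A retraction.} Let $\mathfrak G\subset\M_c$ be the open substack where $\nu(E)\le\nu_0$ and $W^\vee\otimes E$ is $(n-e_1)$-regular. It is contained in $\mathfrak O$. By Proposition \ref{Reg}, the choice of $\nu_0$, and Step 3, the inclusions of $\mathfrak G$ into $\M_c$ and into $\mathfrak O$ are $m$-equivalences. Let $Q_{\mathfrak G}\subset Q(W)$ consist of the pairs $(F,\varphi)$ with $E\in\mathfrak G$. For these, $\ext^1(W,A)\le\ext^2(W,W)$, so that $Q_{\mathfrak G}\subset Q(W)^\circ$. By Proposition \ref{Bertini} and Lemma \ref{Bundle}, $Q_{\mathfrak G}\to\mathfrak G$ is an $m$-equivalence. Thus, the composition
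\[
\HH(\M_c)\cong\HH(\mathfrak O)\lra\HH(Q(W)^\circ)\lra\HH(Q_{\mathfrak G})
\]
is bijective. Its first arrow is injective, and (\ref{QJ}) finishes the proof.
\end{proof}

\subsection{Conclusion of the proof}

By Lemma \ref{Aux}, we may choose $B$-stable balanced bundles $W_1,\dots,W_h$ whose second Chern classes represent all residues modulo $h$. By Riemann--Roch,
\[
\chi(F)-\chi(W_i)=\chi(L)-\chi(\Oh_X)-\bigl(c_2(F)-c_2(W_i)\bigr).
\]
For large $c$, there is one integer $j$, such that all the numbers
\[
N_i:=c_2(F)-c_2(W_i)-j\,L\cdot H,\qquad i=1,\dots,h,
\]
lie between $N_0$ and $2L\cdot H$. They represent all residues modulo $h$, and the pairs $(N_i,rn)$ are admissible. By Propositions \ref{Upper} and \ref{RankOne} and Corollary \ref{Period}, $\HH(\M_c)$ embeds into $\HH(\Hi_N)$ for \textbf{every} $N\ge N_0$. Together with Proposition \ref{Lower}, this gives
\[
\#\HH(\Hi_c)\le\#\HH(\N_c)=\#\HH(\M_c)\le\#\HH(\Hi_N).
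\]
For $N=c$, we see that the surjection $\iota^*$ is bijective. Exchanging the roles of two large numbers $c$ and $N$, we see that all these embeddings are isomorphisms, so that the groups do not depend on $c$.\qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary A]
As $c_0$ does not depend on $\Lambda$, the theorem also holds with coefficients in $\Z_\ell$ and $\Q_\ell$. The gerbe $\M_c\to M_c$ carries a line bundle of weight $r$, namely the determinant at a point of $X$. By Leray--Hirsch, $H^*(\M_c,\Q_\ell)\cong H^*(M_c,\Q_\ell)\otimes H^*(B\Gm,\Q_\ell)$. So, $M_c$ and $X^{[c]}$ have the same Betti numbers up to degree $m$, and the series is the limit of G\"ottsche's formula \cite{Go}.

Let $P$ be the abelian variety $\Pic^0(X)_{\rm red}$. The moduli space with varying determinant is, up to a universal homeomorphism, the quotient of $M_c\times P$ by the group of $r$-torsion points $\eta\in P(k)$. It suffices to show that tensoring by $\eta$ acts trivially on $\HH(\N_c)$. The morphisms
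\[
Z\longmapsto(I_Z\otimes\xi\otimes\alpha^{1-r})\oplus\alpha^{\oplus(r-1)},\qquad\alpha\in P,
\]
form a connected family, so that they all induce the same map on cohomology. For $\alpha=\Oh_X$ and $\alpha=\eta$, they are $\iota$ and $\iota\otimes\eta$. Since $\iota^*$ is injective, we are done.
\end{proof}

\begin{proof}[Proof of Corollary B]
Here, $M_c$ is projective and has a universal sheaf (\cite{HL}, Section 4.6), so that $\M_c\cong M_c\times B\Gm$. In the $p$-case, the factor $B\Gm$ does not contribute. In the $\ell$-case, $H^i(Y\times B\Gm,\Lambda)\cong\bigoplus_{j\ge0}H^{i-2j}(Y,\Lambda)$, and the first claim follows by induction on $i$ and cancellation for finite abelian groups.

The fibers of $X^{[c]}\to\Sym^cX$ are connected, projective, and paved by affine spaces \cite{ES}. Since $H^*_c(\mathbb A^j,\Z/p)=0$ for $j>0$, they are acyclic in the $p$-case. Hence,
\[
H^i(M_c,\Q_p)\cong H^i(\Sym^cX,\Q_p)\cong H^i(X^c,\Q_p)^{S_c}.
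\]
As $H^j(X,\Q_p)=0$ for $j>2$, the K\"unneth formula gives the second claim. Finally, for a projective scheme $Y$, the Artin--Schreier sequence identifies $H^i(Y,\Z/p)\otimes k$ with the largest subspace of $H^i(Y,\Oh_Y)$ on which Frobenius is bijective.
\end{proof}

\end{document}
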